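\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\SLE}{\operatorname{SLE}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Cr}{\operatorname{Cr}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\newtheorem{Conj}{Conjecture}

\title{Loops and triangles:\\ rotation invariance of the critical $O(n)$ model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The critical loop $O(n)$ model on the hexagonal lattice is expected to be described by $\SLE_\kappa$, where $\kappa$ ranges over $[3,4]$ as $n$ ranges over $[1,2]$. We prove that for all these values of $n$ the model is rotation invariant at large scales. The proof rests on an exact balance of forces and torques for a discrete stress. Clusters inscribed in triangles determine the direction of the forces.
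\end{abstract}

\section{Introduction}

Two families of lattice models have guided the study of Schramm--Loewner Evolutions: FK percolation, for $4\le\kappa<8$, and the critical loop $O(n)$ model, for $\kappa\le4$. In \cite{D}, Dub\'edat attached a planar shape to each $\SLE_\kappa$ and deduced simple predictions for lattice models in triangles and strips. Behind all such predictions lies the assumption that a critical model forgets the directions of its lattice.

For FK percolation with $1\le q\le4$ this is now a theorem. Duminil-Copin, Kozlowski, Krachun, Manolescu and Oulamara \cite{DKKMO} proved rotation invariance on the square lattice, and Hansen and Manolescu \cite{HM} extended it to periodic isoradial graphs. Conformal invariance is the subject of the recent preprints \cite{O} and, for $q=4$, \cite{ADHLM}.

Much less is known about the second family. Nienhuis \cite{N1} predicted that the loop $O(n)$ model on the hexagonal lattice is critical at
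$$x_c(n)=\big(2+\sqrt{2-n}\big)^{-1/2},$$
and its interfaces should converge to $\SLE_\kappa$ with $n=-2\cos(4\pi/\kappa)$, $\kappa\le4$ (see \cite{Sm}). The case $n=1$ is the Ising model, which is conformally invariant \cite{CS}. For $1\le n\le2$, Duminil-Copin, Glazman, Peled and Spinka \cite{DGPS} proved that loops occur at all scales. To our knowledge, for $1<n<2$ the scaling limits were not known to be invariant under any rotation besides those of the lattice. An extension of rotation invariance to loop models is anticipated in \cite{DKKMO}. However, the proof given there composes star-triangle couplings, and for the $O(n)$ model every Yang--Baxter move in a non-regular hexagon involves negative weights.

Here we prove that the critical loop $O(n)$ model is rotation invariant at large scales for every $n\in[1,2]$ (Theorem \ref{main}). We do not prove scale invariance, and so the convergence to SLE remains open.

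We never leave the regular lattice. Each observable induces a tension on every edge of the dual triangular lattice. The resulting force vanishes at the sites where the observable depends only on topology. Since tensions act along edges, the total torque vanishes too, once we have shown that none escapes to infinity. We apply this to observables that record which lines are reached by the large clusters. The forces then sit at extreme points of clusters. Balancing them on triangles shows that they are normal to the lines, with a strength that does not depend on the direction. The torque is therefore proportional to the derivative of the observable under rotation.

Two ingredients come from earlier work. Chelkak, Glazman and Smirnov \cite{CGS} defined a discrete stress tensor by differentiating the integrable weights of \cite{N2}, and found its local relations. Lemma \ref{local} is a relation of this kind, which we verify directly. From \cite{DKKMO} we take the idea of following extreme points of clusters by means of a half-plane incipient infinite cluster, and of using small clusters as ``nails'' to locate large ones.

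\section{The loop $O(n)$ model}

Let $\omega=e^{i\pi/3}$ and let $\T=\Z+\omega\Z$ be the triangular lattice. Its sites are the faces of a hexagonal lattice. A configuration $\sigma$ gives a sign to each site. A \emph{cluster} is a connected component of sites of one sign, and the loops of the model are the boundaries between clusters. A configuration with finitely many minus sites has weight
$$W(\sigma)=x^{|\sigma|}\,n^{\ell(\sigma)}.$$
Here $|\sigma|$ is the number of triangles carrying both signs (the total length of the loops), and $\ell(\sigma)$ is the number of finite clusters (the number of loops). Throughout, $1\le n\le2$, $x=x_c(n)$ and $y=x^{-2}\ge2$, so that
\begin{equation}\label{crit}
y^2-4y+n+2=0.
\end{equation}
Let $\mu^\pm_D$ be the corresponding probability measures with all sites outside a finite set $D$ of sign $\pm$. We use two results of \cite{DGPS}.

\begin{itemize}
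\item[(P1)] Since $n\ge1$ and $nx^2\le1$, the weights satisfy the FKG lattice condition. Hence the measures remain positively associated when some signs are fixed or external fields are added, and they increase with the fixed signs.
\item[(P2)] There is $c>0$ such that, for any boundary conditions and $k>1$, the annulus between concentric lattice hexagons of sides $k$ and $2k$ contains a loop around its hole with probability at least $c$.
\end{itemize}

In particular $\mu_D^+$ and $\mu_D^-$ have a common limit $\mu$ as $D\uparrow\T$. It has only finite clusters, and it is invariant under the symmetries of $\T$ and under the exchange of signs.

A \emph{quad} $Q$ is the image of $[0,1]^2$ under a homeomorphism of the plane. Let $\Cr(Q)$ be the event that the plus hexagons contain a curve in $Q$ joining its left and right sides.

\begin{Thm}\label{main}
Let $1\le n\le2$ and $x=x_c(n)$. For any quads $Q_1,\dots,Q_k$,
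$$\lim_{N\to\infty}\ \sup_{\varphi}\Big|\mu\Big(\bigcap_j\Cr(Ne^{i\varphi}Q_j)\Big)-\mu\Big(\bigcap_j\Cr(NQ_j)\Big)\Big|=0.$$
Consequently every subsequential scaling limit, in the quad-crossing topology of \cite{SS}, is invariant under all rotations.
\end{Thm}

We write $z\cdot z'$ and $z\wedge z'$ for the real and imaginary parts of $\bar zz'$. Let $B_r$ be the set of sites with $|z|\le r$, and $A(r,R)=B_R\setminus B_r$. A cluster \emph{of} a region is a cluster of the configuration restricted to that region. For a unit vector $\nu$ and a finite cluster $C$, let
$$h_\nu(C)=\max_{z\in C}z\cdot\nu.$$
The \emph{top} of $C$ is the site where the maximum is attained; ties are broken by maximizing $\nu\wedge z$. In estimates, $c$ and $C$ denote positive constants.

The weight $n^\ell$ is not local, so we record a form of (P2) that applies next to an explored cluster.

\begin{Lem}\label{rsw}
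Let $\varepsilon>0$ and let $r$ be large. Let $V$ have diameter at most $r$, and let $U$ be a set of sites in the $\varepsilon r$-neighbourhood $V'$ of $V$. Condition on the signs outside $U$, and suppose that all sites of $V'\setminus U$ adjacent to $U$ are plus. Then, with probability at least $c(\varepsilon)$, no minus path in $U$ of diameter at least $\varepsilon r$ meets $V$.
\end{Lem}

\begin{proof}
Cover $V$ by boundedly many hexagons of side about $\varepsilon r/20$. By (P1) it suffices to treat one of them. Let $D$ be the concentric hexagon three times as large. Condition also on $U\setminus D$, and lower all signs outside $D$ to minus.

Let $U_0$ be a component of $U\cap D$. Since $D$ is a triangulated disc, the neighbours of $U_0$ in any one component of $D\setminus U_0$ form a connected set, and they are plus. The minus neighbours of $U_0$ are connected to each other outside $D$. So the conditional law on each $U_0$, and hence on $U\cap D$, is unchanged if all of $D\setminus U$ is made plus. This law dominates $\mu^-_D$, and (P2) applies.
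\end{proof}

The lemma, with either sign, has the following usual consequences.

\begin{itemize}
\item[(R1)] Crossings and circuits of a fixed shape have probability at least $c$, given the signs outside a neighbourhood of the shape. A cluster crosses $A(r,R)$ with probability at most $C(r/R)^c$.
\item[(R2)] Given some minus clusters of $A(r,R)$, with $R\ge2r$, another one crosses it with probability at most $\min(1-c,C(r/R)^c)$. So the number of clusters crossing $A(r,2r)$ has bounded mean. By translation invariance and (R1), the probability that $0$ is the top of a minus cluster of diameter at least $R$ is of order $R^{-2}$.
\item[(R3)] If $E$ depends on $B_r$ and $E'$ on the complement of $B_{1.1r}$, then $\mu(E\cap E')$ is of order $\mu(E)\mu(E')$.
\item[(R4)] If the sides of $Q$ are moved slightly, then $\Cr(Ne^{i\varphi}Q)$ changes by an event of small probability, uniformly in $\varphi$ and large $N$.
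\end{itemize}

For (R3), couple a boundary condition $\tau$ on $B_{1.1r}$ monotonically with the plus one, revealing first the minus clusters of the lower configuration that touch the boundary. If that configuration has a plus circuit around $B_r$, the two agree in $B_r$. Thus $\mu^+(E)\ge c\mu^\tau(E)$. Revealing instead the plus clusters of the upper configuration gives the converse bound. Property (R4) is the lowest-crossing argument of \cite[Lemma 5.1]{SS}: a crossing that ends near a side is extended to it by Lemma \ref{rsw}, used at many scales around its endpoint.

\section{A discrete stress}

Let $e=ab$ be an edge of $\T$, and let $c,d$ be the apexes of the two triangles containing it. Define
$$g_e(\sigma)=\begin{cases}
x^2&\text{if the four signs agree,}\\
1-y/2&\text{if one apex differs from the other three sites,}\\
y/2&\text{if one endpoint differs from the other three sites,}\\
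1&\text{if }\sigma_a\ne\sigma_b\text{ and }\sigma_c\ne\sigma_d,\\
1-y&\text{if }\sigma_a=\sigma_b\ne\sigma_c=\sigma_d.
\end{cases}$$
In the last case we call $e$ a \emph{bridge}. We then write $\sigma^e$ for the same signs on the triangulation in which $ab$ is flipped to $cd$. For a function $F$ defined on configurations, including flipped ones, set
$$T_eF(\sigma)=g_e(\sigma)F(\sigma)+\one_{\{e\text{ is a bridge}\}}\,n^{\ell(\sigma^e)-\ell(\sigma)}F(\sigma^e).$$
We think of $\mu(T_eF)$ as a tension. The \emph{force} at a site $v$ is the vector
$$f_v(F)=\sum_{v'\sim v}(v'-v)\,\mu(T_{vv'}F).$$

Fix all signs except $\sigma_v$. A \emph{filling} of the hexagon around $v$ is a choice of $\sigma_v$, possibly with one bridge at $v$ flipped. It partitions the six neighbours of $v$ according to their connections in the hexagon.

\begin{Lem}\label{local}
If $F$ depends on the filling only through this partition, then
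$$\sum_{\sigma_v=\pm}W(\sigma)\sum_{v'\sim v}(v'-v)\,T_{vv'}F(\sigma)=0.$$
\end{Lem}

\begin{proof}
Take $v=0$, and collect the terms with a given partition. Among them $\ell$ is constant, except that it is larger by one when $\{0\}$ is a cluster. We list the signs at $1,\omega,\dots,\omega^5$. Up to symmetry there are eight cases.

\begin{itemize}
\item $({+}{+}{+}{+}{+}{+})$ and $({-}{+}{+}{-}{+}{+})$. The sum is invariant under rotation by $\pi$, so it vanishes. The same holds for $({-}{-}{-}{+}{+}{+})$, after exchanging signs.

\item $({-}{+}{+}{+}{+}{+})$. There is one partition. By \eqref{crit}, the sum is
$$x^6\big[(1-y)+1-y+n\big]+x^2\big[\tfrac y2+(1-\tfrac y2)-2x^2\big]=x^6(y^2-4y+n+2)=0.$$

\item $({-}{-}{+}{+}{+}{+})$. There is one partition, and the sum is
$$(1+\omega)\big[x^5(1-y)+x^3(1-x^2)\big]=0.$$

\item $({+}{-}{+}{+}{+}{-})$. According as the two minus sites are joined or not, we get
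\begin{align*}
x^6\big[\tfrac y2+(1-y)-1-\tfrac y2\big]+x^4&=0,\\
x^4\big[(1-y)+\tfrac y2-(1-\tfrac y2)-x^2\big]+x^6(\omega+\omega^5)&=0.
\end{align*}
The last term of each sum comes from flips.

\item $({-}{+}{-}{-}{+}{+})$. If the minus sites are joined, the sum is $x^5$ times
$$\big[(1-y)+\omega\tfrac y2+(\omega^2-1)(1-\tfrac y2)-\omega-\omega^2\big]+\omega=-\tfrac y2(1-\omega+\omega^2)=0.$$
The other partition follows by a reflection and an exchange of signs.

\item $({+}{-}{+}{-}{+}{-})$. The two partitions without a flip have threefold symmetry. Each of the other three comes from two flips of equal weight, on opposite edges. \qedhere
\end{itemize}
\end{proof}

Call $F$ \emph{local} if it depends on finitely many sites and edges. By the lemma, only finitely many forces $f_v(F)$ are then nonzero. Each edge contributes nothing to the total force and to the total torque. This does not yet show that they vanish, because the tensions need not be summable. We use monotonicity to exclude a contribution from infinity.

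\begin{Prop}\label{balance}
For every local $F$,
$$\sum_vf_v(F)=0\qquad\text{and}\qquad\sum_vv\wedge f_v(F)=0.$$
\end{Prop}

\begin{proof}
Let $w_z=\max(0,1-e^{|z|-R})$, and let $\mu_R$ be proportional to $W(\sigma)\prod_{\sigma_z=-}w_z$. Put $\tilde F=F-\mu_R(F)$, and let $f_v^R$ be the force of $\tilde F$ under $\mu_R$. Far outside $B_R$ all signs are plus and the tensions are zero. So both identities hold for $f_v^R$.

By (P1), $\mu_R\to\mu$ as $R\to\infty$. Since $\mu$ has only finite clusters and $f_v(1)=0$, we get $f_v^R\to f_v(F)$ for each $v$. It remains to show that
\begin{equation}\label{far}
\liminf_{R\to\infty}\ \sum_{v\text{ far}}(1+|v|)\,|f_v^R|=0,
\end{equation}
where ``far'' means at distance more than $3$ from the support of $F$.

The extra weight at $v$ equals $w_v+(1-w_v)\one_{\sigma_v=+}$. For far $v$, Lemma \ref{local} removes the first term, and
$$f_v^R=(1-w_v)\sum_{v'\sim v}(v'-v)\Cov_R\big(\one_{\sigma_v=+}T_{vv'}1,\,F\big).$$
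Suppose first that $F$ is increasing, and let $\gamma_z=\Cov_R(\one_{\sigma_z=+},F)\ge0$. We claim that each covariance above is bounded in absolute value by
\begin{equation}\label{cov}
C\sum_{|z-v|\le2,\ w_z>0}\gamma_z/w_z.
\end{equation}
Decompose according to the signs $\eta$ within distance $2$ of $v$. Both functions $\sum_{|z-v|\le2}\one_{\sigma_z=+}\pm\one_\eta$ are increasing, so $|\Cov_R(\one_\eta,F)|\le\sum_{|z-v|\le2}\gamma_z$. This handles the term $g_e$.

Now let $e=ab$ be a bridge of $\eta$, with $|a|\le|b|$, and say that $a,b$ are plus. Since $|a|^2+|b|^2<|c|^2+|d|^2$ and $c,d$ are minus, we have $w_a>0$. Let $\eta'$ be $\eta$ with $a$ made minus. We can pass from $\eta$ to $\eta'$ in two steps.
\begin{itemize}
\item Flip $e$. This changes $\ell$ by $\one\{a,b\text{ not joined without }e\}-\one\{c,d\text{ not joined}\}$.
\item Make $a$ minus, after which the flip has no effect on clusters. This changes $\ell$ by the number of plus clusters less the number of minus clusters adjacent to $a$, both counted with $a$ deleted.
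\end{itemize}
Both changes are decreasing functions of the signs outside $\eta$. Hence, by (P1), the mean of $F$ under $\mu_R(\cdot\,|\,\eta)$ tilted by $n^{\ell(\sigma^e)-\ell(\sigma)}$ lies between $\mu_R(F\,|\,\eta')$ and $\mu_R(F\,|\,\eta)$.

The law of the other signs near $v$ given $\sigma_a=+$ dominates their law given $\sigma_a=-$. Using (P1) again, we find
$$\mu_R(\eta)\big[\mu_R(F\,|\,\eta)-\mu_R(F\,|\,\eta')\big]
\le\mu_R(\sigma_a=+)\big[\mu_R(F\,|\,\sigma_a=+)-\mu_R(F\,|\,\sigma_a=-)\big].$$
The right side is $\gamma_a/\mu_R(\sigma_a=-)\le C\gamma_a/w_a$. If $a,b$ are minus, the same argument gives $\gamma_a/\mu_R(\sigma_a=+)\le C\gamma_a$. This proves \eqref{cov}.

The numbers $1-w_z$ at nearby sites are comparable, and $\partial_Rw_z=1-w_z$ when $w_z>0$. Therefore, for almost every $R$,
$$\sum_{v\text{ far}}(1+|v|)\,|f_v^R|\le CR\sum_{w_z>0}\frac{1-w_z}{w_z}\,\gamma_z=-CR\,\partial_R\mu_R(F).$$
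A general $F$ is a difference of two increasing local functions, and the bound holds with their sum on the right. A bounded monotone function of $R$ cannot have a derivative of size at least $c/R$ for almost all large $R$. This gives \eqref{far}.
\end{proof}

\section{Extreme points of clusters}

Let $H$ be a closed half-plane whose boundary passes within distance $r$ of $0$. Let $\A(r,R)$ be the event that some minus cluster of $A(r,R)$ crosses this annulus and lies in $H$.

\begin{Lem}\label{arms}
Uniformly in $H$ and $2\le r<R$, we have $\mu(\A(r,R))\le C(r/R)^2$. The probability that, in addition, a second minus cluster crosses $A(r,R)$ is at most $C(r/R)^{2+c}$.
\end{Lem}

\begin{proof}
We may take $r$ and $R/r$ large. Given the signs in $A(2r,R/2)$, consider the event that one of its minus crossing clusters is not joined within $A(r,R)$ to the complement of $H$. This event is increasing. So, at constant cost, we may add plus circuits in $A(r,2r)$ and $A(R/2,R)$. There is then a whole minus cluster in $H\cap B_R$ that crosses $A(2r,R/2)$.

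Given such a cluster, with probability at least $c$ no other minus cluster crosses $A(4r,5r)$, by Lemma \ref{rsw}. These events are disjoint for different clusters. Let $\K$ be the union of the minus clusters that leave $(H\cup B_{5r})\cap B_R$. We have shown that, with probability at least $c\mu(\A(r,R))$, the set $\K$ avoids $B_{4r}$ and a minus path outside $\K$ crosses $A(2r,R/2)$.

Reveal $\K$. By (P1) and (R1) we may add, at constant cost, a minus circuit in $A(2r,3r)$. This creates a cluster of diameter at least $R/4$ whose top, in the direction normal to $H$, lies in $B_{5r}$. By (R2), that has probability at most $C(r/R)^2$.

For the second claim, let $Z$ count the minus crossing clusters in $H$. By (R2), $\mu(Z\one_{Z\ge2})\le\mu(Z)/2$, so $\mu(Z)\le2\mu(\A(r,R))$. By (R2) again, the probability in question is at most $C(r/R)^c\mu(Z)$.
\end{proof}

Now fix a unit vector $\nu$, take $H=\{z:z\cdot\nu\le0\}$, and put $E_L=\A(2,L)$. By Lemma \ref{arms} and (R2), $\mu(E_L)$ is of order $L^{-2}$. We show that, given $E_L$, the configuration near $0$ forgets the distant one. The method goes back to Kesten \cite{Ke}; see also \cite{GPS,DKKMO}.

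\begin{Lem}\label{iic}
The measures $\mu(\cdot\,|\,E_L)$ converge to a measure $\lambda$. For all $m$ and $\varepsilon>0$ there is $M>m$ such that
$$\big|\mu(fG\,|\,E_L)-\lambda(f)\,\mu(G\,|\,E_L)\big|\le\varepsilon$$
whenever $L\ge2M$, $f$ depends on $B_m$, $G$ depends on the complement of $B_M$, and $|f|,|G|\le1$.
\end{Lem}

\begin{proof}
We may take $m$ large. Let $K$ be large and $\beta,\theta$ small. Consider the annuli $S_k=A(r_k,Kr_k)$, where $r_k=m(8K)^k$ and $1\le k\le J$, and put $M=r_{J+2}$. With $\rho=Kr_k$, the gap between $S_k$ and $S_{k+1}$ is $A(\rho,8\rho)$. For $t=2,7$, let $V_t$ be the arc $\{|z|=t\rho,\ z\cdot\nu\le-\beta\rho\}$.

\smallskip\noindent\emph{Good annuli.}
Suppose that $S_k$ has exactly one minus crossing cluster. Let $O_k'$ be the event that its extension to $A(r_k,4\rho)$ lies in $H$, and that its extension to $A(r_k,3\rho)$ comes within distance $1$ of $V_2$. Let $O_k$ require in addition a plus circuit in $A(3\rho,4\rho)$. Define inward events $P_{k+1}'$ and $P_{k+1}$ for $S_{k+1}$ in the same way, with $5\rho,6\rho,V_7$ in place of $4\rho,3\rho,V_2$.

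A configuration $s$ on $S_k$ is \emph{good} if it has exactly one minus crossing cluster and both $\mu(O_k\,|\,s)$ and $\mu(P_k\,|\,s)$ are at least $\theta$.

Given the signs in $A(r_k,3\rho)$, the event $O_k'$ is increasing. Hence $\mu(O_k\,|\,s)\ge c\mu(O_k'\,|\,s)$, and likewise for $P_k$. If $E_L$ holds and $S_k$ is bad, then one of the following occurs.
\begin{itemize}
\item $\A(r_k,Kr_k)$ holds with two crossing clusters. This has probability at most $CK^{-2-c}$.
\item $O_k'$ or $P_k'$ fails because the cluster passes between the arc and $\partial H$. This needs an arm of probability at most $C\beta^c$.
\item $O_k'$ holds although $\mu(O_k\,|\,s)<\theta$, or the same for $P_k$. This has probability at most $C\theta$.
\end{itemize}
Multiplying by the probabilities of $\A(2,r_k/2)$ and $\A(8Kr_k,L)$, as (R3) allows, we obtain
\begin{equation}\label{bad}
\mu(S_k\text{ is bad}\,|\,E_L)\le C\big(K^{-c}+K^2\beta^c+K^2\theta\big).
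\end{equation}
Choose $K$, and then $\beta$ and $\theta$, to make this much smaller than $\varepsilon$. Constants may now depend on these choices.

\smallskip\noindent\emph{Gluing.}
Condition on good configurations $s$ on $S_k$ and $s'$ on $S_{k+1}$. In this step clusters are those of $A(r_k,Kr_{k+1})$. Let $\mathcal J$ be the event that the two crossing clusters belong to one cluster, which lies in $H$. We claim that $\mu(\mathcal J\,|\,s,s')\ge c$.

Let $V_0$ be the union of $V_2$, $V_7$ and the radial segment between their midpoints. Let $V$ be its $\beta\rho/4$-neighbourhood. By (R3), $O_k\cap P_{k+1}$ has probability at least $c\theta^2$. So with at least this probability both clusters lie in $H$ and reach $V_0$. Given these two clusters, Lemma \ref{rsw} shows that with probability at least $c$ the union $\K$ of the minus clusters leaving $H$ avoids $V$.

Now condition on $\K$ instead. That both clusters reach $V_0$ is a decreasing event. We may therefore add, at constant cost, a minus circuit in $V$ around $V_0$. It joins the two clusters without meeting $\K$, which proves the claim.

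\smallskip\noindent\emph{Coupling.}
A good annulus is crossed by exactly one loop, whatever happens on its two sides. Moreover $E_L$ splits into a condition on the inner side and a condition on the outer side. Thus the two sides are conditionally independent under $\mu(\cdot\,|\,E_L)$.

Given a good $s'$ on $S_{k+1}$, the probability of a good $s$ on $S_k$ is then proportional to
$$\mu(s,\text{ inner condition for }s\,|\,s')\;\mu(\mathcal J\,|\,s,s').$$
By (R3) and the gluing step, this is comparable to a function of $s$ alone. So for two good values of $s'$, the laws of $s$ have, on good configurations, a common part of mass at least $c$ times the smaller of their two probabilities of being good.

Sample $\mu(\cdot\,|\,E_L)$ and $\mu(\cdot\,|\,E_{L'})$ independently outside $B_M$, and continue inwards. Whenever both copies are good on $S_{k+1}$, couple them maximally on $S_k$. Once they agree on a good annulus, let them agree inside it. Each index $k$ for which both copies are good on both $S_k$ and $S_{k+1}$ gives such an agreement with conditional probability at least $c$.

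By \eqref{bad} and Markov's inequality, there are at least $J/2$ such indices, except with probability much smaller than $\varepsilon$. For large $J$ the copies therefore agree on $B_m$ with probability at least $1-\varepsilon/2$. This proves convergence. The second copy is independent of the signs of the first outside $B_M$, so the inequality follows on letting $L'\to\infty$.
\end{proof}

\section{Forces and triangles}

\subsection{The force along a line}

Fix finitely many unit vectors $\nu_j$, each with a sign attached to it. Given thresholds $u=(u_j)$, let line $j$ be $\{z\cdot\nu_j=Nu_j\}$. A cluster $C$ of the sign attached to $j$ receives the \emph{bit}
$$b_j(C)=\one\{h_{\nu_j}(C)>Nu_j\}.$$
The thresholds will have a smooth, compactly supported density $\chi$. A local function $F=\Psi(\sigma,b)$, which depends on $N$ and $u$, is \emph{admissible} if the following hold for some $\alpha>0$ and large $N$.
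\begin{itemize}
\item[(a)] Only clusters contained in $B_{N/\alpha}$ and of diameter at least $\alpha N$ affect $F$. This remains true if the values $h_{\nu_j}(C)$ are changed by at most $1$.
\item[(b)] Changing one bit changes $\Psi$ by at most $1$.
\item[(c)] Suppose that the configuration is modified inside a disc of bounded radius. If this preserves the connections within the disc between its boundary sites, and the bits of the clusters that leave the disc, then it preserves $\Psi$.
\end{itemize}

Put $\bar F=\int F\chi(u)\,du$. Let $\Delta_j(C)$ be the value of $\Psi$ with $b_j(C)$ set to $0$, less its value with $b_j(C)$ set to $1$. Regarded as a function of the numbers $h_{\nu_j}(C)$, the average $\bar F$ is Lipschitz. Where these numbers are distinct for distinct clusters,
\begin{equation}\label{der}
\frac{\partial\bar F}{\partial h_{\nu_j}(C)}=-\frac1N\int\Delta_j(C)\,\chi(u)\,du^{(j)}.
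\end{equation}
Here $du^{(j)}$ is integration over the other thresholds, with $Nu_j=h_{\nu_j}(C)$. Let $p_{j,v}$ be the expectation of this integral on the event that $v$ is the top, in direction $\nu_j$, of a cluster $C$ of the sign attached to $j$. By (a), (b) and (R2), $|p_{j,v}|\le CN^{-2}$. Both $p_{j,v}$ and $f_v(\bar F)$ vanish unless $|v|=O(N)$.

\begin{Prop}\label{force}
There is a map $\Gamma$ from unit vectors to the plane, commuting with the symmetries of $\T$ that fix $0$, such that for every admissible $F$
$$Nf_v(\bar F)=-\sum_jp_{j,v}\,\Gamma(\nu_j)+o(N^{-2}),$$
uniformly in $v$. Moreover $\Gamma(i)\cdot i>0$.
\end{Prop}

\begin{proof}
Let $F_v$ be $F$ with the site $v$ ignored in the computation of the bits. By (c) and Lemma \ref{local}, $f_v(F_v)=0$. The difference $F-F_v$ vanishes unless $v$ lies beyond some line $j$, at a distance $s\in(0,1]$, and is the only site of a large cluster beyond that line.

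Take $v$ as the origin, write $\nu=\nu_j$, and suppose by symmetry that the sign attached to $j$ is minus. Let $L=\alpha N/3$. Let $I_s$ indicate that $0$ is minus, that its cluster leaves $B_L$, and that $0$ is the only site of this cluster with $z\cdot\nu>-s$. Let $X$ indicate that $0$ is the top of a minus cluster leaving $B_L$. The functions $X(\sigma)$, $I_s(\sigma)$ and $I_s(\sigma^e)$, for $e\ni0$, all vanish off $E_L$.

We use constants $m_0\ll m\ll M\ll M'$, chosen in this order. The thresholds for which two lines meet $B_{M'+2}$ have mass $O(N^{-2})$. By Lemma \ref{arms} they contribute $O(N^{-3})$ to $Nf_v(\bar F)$. They contribute the same order to $p_{j,v}$, and we discard them. For the remaining thresholds $F-F_v=-I_s\Delta_j$, where $\Delta_j$ refers to the cluster of $0$. Hence line $j$ contributes
\begin{equation}\label{line}
-\int_0^1ds\int\sum_{v'\sim0}v'\,\mu\big(T_{0v'}(I_s\Delta_j)\big)\,\chi(u)\,du^{(j)}
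\end{equation}
to $Nf_v(\bar F)$, with line $j$ at distance $s$ below $0$. Setting $s=0$ in $\chi$ costs $O(N^{-3})$.

\smallskip\noindent\emph{Separating the scales.}
Let $\mathcal B$ be the event that $E_L$ holds together with one of the following.
\begin{itemize}
\item Two minus clusters cross $A(m_0,m)$, or two cross $A(M,M')$.
\item There is a site $z$ within distance $1$ of $\partial H$, with $m_0<|z|\le CN$, around which $\A(2,\min(|z|/3,L))$ occurs.
\end{itemize}
By Lemma \ref{arms} and (R3), a site $z$ contributes at most $C|z|^{-4}(|z|/L)^2$ if $|z|\le L/4$, and at most $CL^{-4}$ otherwise. Thus
\begin{equation}\label{exc}
\mu(\mathcal B)\le CL^{-2}\big((m_0/m)^c+(M/M')^c+1/m_0+1/N\big).
\end{equation}

We next define a function $G$. Suppose that $A(M,M')$ has a unique minus crossing cluster, and that its extension to the complement of $B_M$ lies in $H$. Then let $G$ be the value of $\Delta_j$ for the cluster containing it, with line $j$ through $0$. Otherwise let $G=0$. By (a) and (c), $G$ depends only on the complement of $B_M$.

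Define $X^m$ and $I_s^m$ like $X$ and $I_s$, but using the cluster of $0$ in $B_m$, which is required to reach the boundary of $B_m$. Off $\mathcal B$, we have
$$X\Delta_j=X^mG\,\one_{E_L},\qquad I_s\Delta_j=I_s^mG\,\one_{E_L},$$
and the second identity also holds for flipped configurations. Indeed, uniqueness in $A(m_0,m)$ shows that the large cluster is the union of its part connected to $0$ in $B_m$ and of a cluster of the complement of $B_{m_0}$. The exclusion of the sites $z$ shows that neither the latter cluster nor any other relevant minus cluster has its top within distance $1$ of $\partial H$.

On $E_L\setminus\mathcal B$ the number $\ell(\sigma^e)-\ell(\sigma)$ can also be computed in $B_m$. With this convention,
$$Y^m=\int_0^1\sum_{v'\sim0}v'\,T_{0v'}I_s^m\,ds$$
depends only on $B_m$, and it is bounded uniformly in $m$.

Now apply Lemma \ref{iic} and \eqref{exc}. Up to errors that are arbitrarily small multiples of $N^{-2}$, the quantity \eqref{line} equals $-\lambda(Y^m)\Sigma$ and $p_{j,v}$ equals $\lambda(X^m)\Sigma$, where
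$$\Sigma=\int\mu(G\one_{E_L})\,\chi(u)\,du^{(j)}=O(N^{-2}).$$
By (R2), $\lambda(X^m)\ge c$. Let $\Gamma(\nu)$ be a limit point of $\lambda(Y^m)/\lambda(X^m)$ as $m\to\infty$, along a subsequence common to the images of $\nu$ under the lattice symmetries. The asserted formula follows. The choice of tie-breaking rule does not spoil the symmetry. Indeed, $\mu(X)$ counts clusters per site, so it does not depend on the rule up to $o(L^{-2})$, and hence neither does the limit of $\lambda(X^m)$.

\smallskip\noindent\emph{The sign.}
Take $\nu=i$. Then $I_s^m$ equals a single function $I^m$ for $s\le\sqrt3/2$, and vanishes for larger $s$. If $I^m(\sigma)=1$, the sites $1,\omega,\omega^2,\omega^3$ are plus, and at least one of $\omega^4,\omega^5$ is minus. The two upward edges have $g_e=y/2$. The two downward edges have values $(1-y,\,1)$ or $(1-y/2,\,1-y/2)$. In both cases the upward total exceeds the downward total by $2(y-1)$.

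Flipping a downward bridge cannot give $I^m=1$, since $0$ would have no minus neighbour left. The other flips have nonnegative vertical component. Hence
$$Y^m\cdot i\ge\tfrac32(y-1)\,I^m.$$
Finally $\lambda(I^m)\ge c$. To see this, start from the event that $\omega^5$ is the top of a minus cluster of diameter at least $3L$. Then make $0$ minus and $1,\omega,\omega^2,\omega^3$ plus, which changes weights by a bounded factor.
\end{proof}

\subsection{Balancing a triangle}

Let $\nu_1,\nu_2,\nu_3$ be non-collinear, with $\sum c_k\nu_k=0$ and all $c_k>0$. The vector $h(C)=(h_{\nu_k}(C))_{k\le3}$ describes a triangle circumscribed about $C$, of size $\sum c_kh_{\nu_k}(C)$. A \emph{frame} is a choice of six thresholds $u_k^-<u_k^+$ with $\sum c_ku_k^->0$. A cluster \emph{fills} the frame if
$$Nu_k^-<h_{\nu_k}(C)\le Nu_k^+,\qquad k=1,2,3.$$
Such a cluster lies in the outer triangle of the frame and has diameter of order $N$.

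\begin{Prop}\label{normal}
There is $a>0$ such that $\Gamma(\nu)=a\nu$ for all $\nu$.
\end{Prop}

\begin{proof}
The number of minus clusters filling a frame is admissible. With independent thresholds, its average is $\sum_C\psi(h(C)/N)$ for a smooth product function $\psi$. Propositions \ref{balance} and \ref{force} give
$$\sum_k\Gamma(\nu_k)\,\mu\Big(\sum_C\partial_k\psi(h(C)/N)\Big)\longrightarrow0.$$
Linear combinations of these $\psi$ approximate in $C^1$ every test function on the half-space $\{\sum c_kh_k>0\}$ of $\R^3$. Let $\pi$ be a subsequential limit, on this half-space, of the intensity measures of the points $h(C)/N$. It exists by (R2), and $\sum_k\Gamma(\nu_k)\,\partial_k\pi=0$ in the sense of distributions.

The measure $\pi$ is invariant under translations of the triangle. So it depends only on the size $t=\sum c_kh_k$, and $\partial_k\pi=c_k\partial_t\pi$. The density of clusters of size at least $t$ is positive and finite, by (R2), so $\partial_t\pi\ne0$. We conclude that
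$$\sum_kc_k\Gamma(\nu_k)=0.$$
Extend $\Gamma$ to the plane by positive homogeneity. It is odd, and the last identity says that $\Gamma(z+z')=\Gamma(z)+\Gamma(z')$ for linearly independent $z,z'$. Hence $\Gamma$ is linear. It commutes with the symmetries of the hexagon, so it is a real multiple of the identity. The multiple is positive by Proposition \ref{force}.
\end{proof}

Now rotate all the vectors $\nu_j$ by an angle $\varphi$. Let $F_\varphi$ be admissible observables for the rotated vectors, with common $\alpha$ and $\chi$. Assume that, locally in $\varphi$, they depend on $\varphi$ only through the bits.

\begin{Cor}\label{rot}
As $N\to\infty$, we have $\sup_\varphi|\mu(\bar F_\varphi)-\mu(\bar F_0)|\to0$.
\end{Cor}

\begin{proof}
Except for countably many $\varphi$, no rotated vector $\nu_j$ is orthogonal to a nonzero lattice vector. The derivative of $h_{\nu_j}(C)$ in $\varphi$ is then $\nu_j\wedge v$, where $v$ is the top of $C$. By \eqref{der} and Propositions \ref{force} and \ref{normal},
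$$\frac d{d\varphi}\mu(\bar F_\varphi)=\frac1N\sum_{j,v}p_{j,v}\;v\wedge\nu_j=-\frac1a\sum_vv\wedge f_v(\bar F_\varphi)+o(1).$$
The torque vanishes by Proposition \ref{balance}. The middle expression is bounded uniformly in $N$ and $\varphi$, so dominated convergence applies.
\end{proof}

\section{Crossing probabilities}

To prove Theorem \ref{main}, we approximate crossing events by admissible ones. Use coordinates in which a given quad $Q$ is $[0,1]^2$; discs and triangles remain Euclidean. The whole picture is to be multiplied by $Ne^{i\varphi}$. For small $\eta>0$, let
$$Q^+=[4\eta,1-4\eta]\times[-4\eta,1+4\eta],\qquad\Omega=(0,1)\times(-\eta,1+\eta).$$
The two \emph{end zones} are $(0,2\eta)\times(-\eta,1+\eta)$ and its mirror image on the right. The two \emph{side zones} are $(3\eta,1-3\eta)\times(-4\eta,-2\eta)$ and its mirror image on top.

For an equilateral triangle $\triangle$, let $t\triangle$ be its dilate about its centre. Attach to $\triangle$ a random frame, with lower lines between $\triangle$ and $2\triangle$ and upper lines between $7\triangle$ and $8\triangle$. For small $r>0$, place finitely many such frames, of size proportional to $r$, compactly inside the zones. Do this so that every disc of radius $r$ in a zone contains one of them. A \emph{nail} is a minus cluster filling a frame in an end zone, or a plus cluster filling a frame in a side zone. Finally, take a large triangle around the picture, also with random thresholds.

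Let $\mathcal C_Q$ be the event that there is a plus path with the following properties.
\begin{itemize}
\item Its cluster lies in the large triangle.
\item It starts next to a nail of the left end zone, and ends next to a nail of the right end zone.
\item When closed up by a curve in $\Omega$, it has winding number zero around every nail of the side zones.
\end{itemize}
The choice of the closing curve does not matter, since $\Omega$ is simply connected and misses the side zones.

The indicator of a finite intersection of such events is admissible. Conditions (a) and (b) are clear. For (c), move the ends of the path out of the modified disc, along the outer boundaries of their nails, and reroute the path within the disc. Every nail has a site outside the disc, and the winding number around that site does not change. The zones move continuously with $\varphi$, so Corollary \ref{rot} applies to this indicator.

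\begin{Lem}\label{nails}
Given $\eta$ and $\varepsilon>0$, one can choose $r$ and the large triangle so that, for large $N$ and uniformly in $\varphi$ and the thresholds,
$$\mu\big(\Cr(Ne^{i\varphi}Q)\setminus\mathcal C_Q\big)\le\varepsilon,\qquad
\mu\big(\mathcal C_Q\setminus\Cr(Ne^{i\varphi}Q^+)\big)\le\varepsilon.$$
\end{Lem}

\begin{proof}
Condition on the lowest plus crossing $\gamma$ of $Q$. Choose $k$ distinct abscissae in $[\eta/2,3\eta/2]$. At each of them, slide a disc of radius $r$ down from height $1+\eta/2$ until it touches $\gamma$. For small $r$, the concentric discs of radius $4r$ are disjoint and lie in the left end zone. Each sliding disc stops in the unexplored region, and contains a frame, with triangle $\triangle$ say.

Apply Lemma \ref{rsw} in the larger disc, with $U$ the set of sites above $\gamma$ and outside $4\triangle$. With probability at least $c$, there is a plus circuit between $5\triangle$ and $6\triangle$ that is joined to $\gamma$ within the larger disc. Given this, with probability at least $c$ there is a minus circuit between $2\triangle$ and $3\triangle$. The outermost minus cluster that surrounds $2\triangle$ inside the plus circuit is then a nail, and its outer boundary is joined to $\gamma$ within the disc.

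These bounds hold whatever happens in the other discs. So $\gamma$ is attached to a nail in the left end zone, except with probability $(1-c)^k$. The same holds on the right. The resulting path lies in $\Omega$, so its winding numbers vanish. By (R1), its cluster is unlikely to leave the large triangle. This proves the first bound.

If $Q^+$ is not crossed, a minus path crosses it vertically. Apply the same argument to the leftmost such path. With high probability it is attached to nails in both side zones, by a minus path in the column $(3\eta,1-3\eta)\times\R$. No plus path meets this minus path, whereas a closing curve in $\Omega$ has intersection number $\pm1$ with it. So the winding numbers around the two nails differ, and $\mathcal C_Q$ fails.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By (R4), choose $\eta$ so that the crossing events of each $Q_j$ and $Q_j^+$ differ by probability at most $\varepsilon$. Let $F_\varphi$ be the indicator of $\bigcap_j\mathcal C_{Q_j}$. By Lemma \ref{nails}, $\mu(\bar F_\varphi)$ is within $3k\varepsilon$ of the probability that all the quads $Ne^{i\varphi}Q_j$ are crossed. Corollary \ref{rot} gives the limit. Such joint crossing probabilities determine a law on the space of \cite{SS}, and they pass to subsequential limits by (R4).
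\end{proof}

There is also a version in domains. Let $D\ni0$ be a bounded convex domain, for instance a triangle, containing the quads $Q_j$. Let $P_N(t,\varphi)$ be the probability that all the quads $Ne^{i\varphi}Q_j$ are crossed, under $\mu^+$ in $Nte^{i\varphi}D$.

\begin{Cor}
As $N\to\infty$, we have $\int_1^2\sup_\varphi|P_N(t,\varphi)-P_N(t,0)|\,dt\to0$.
\end{Cor}

\begin{proof}
Let $t<t'$. Choose finitely many quads in $t'D\setminus t\bar D$ whose crossings force a plus circuit, and condition $\mu$ on these crossings, after multiplying by $Ne^{i\varphi}$. By (P1), exploring up to the outermost circuit, the conditional probability that the $Q_j$ are crossed lies between $P_N(t',\varphi)$ and $P_N(t,\varphi)$. By Theorem \ref{main} and (R1), it is asymptotically independent of $\varphi$.

Apply this along a grid of values of $t$ with spacing $\varepsilon$. Since $P_N(\cdot,0)$ is monotone with values in $[0,1]$, the integral is $O(\varepsilon)+o(1)$.
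\end{proof}

\section{Related conjectures}

The computation of Corollary \ref{rot} also applies to dilations. For the observables used above it gives
$$N\frac d{dN}\mu(\bar F)=-\frac1a\sum_vv\cdot f_v(\bar F)+o(1).$$
An edge exerts no torque, but it does contribute to this sum, which measures the trace of the stress. Invariance of the scaling limits under dilations would follow from the next statement, which we have not been able to prove.

\begin{Conj}
For every admissible $F$, the sum $\sum_vv\cdot f_v(\bar F)$ tends to $0$.
\end{Conj}

Lemma \ref{local} uses nothing about $x$ except \eqref{crit}. It therefore holds for all $n\in[0,2]$, and also for the second root $y=2-\sqrt{2-n}$, which should correspond to $\kappa\ge4$. Our proof needs (P1) and (P2) as well. It is natural to ask whether they can be replaced on that second branch, or for $n<1$, where the limiting case $n=0$ is the self-avoiding walk.

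\begin{thebibliography}{99}
\bibitem{ADHLM} E. Averous, H. Duminil-Copin, T. He, P. Lammers, I. Manolescu, Conformal invariance of the planar four-state Potts model and its random-cluster representation, arXiv:2610.08507.
\bibitem{CGS} D. Chelkak, A. Glazman, S. Smirnov, Discrete stress-energy tensor in the loop $O(n)$ model, arXiv:1604.06339.
\bibitem{CS} D. Chelkak, S. Smirnov, Universality in the 2D Ising model and conformal invariance of fermionic observables, Invent. Math. 189 (2012).
\bibitem{D} J. Dub\'edat, SLE and triangles, Electron. Commun. Probab. 8 (2003).
\bibitem{DGPS} H. Duminil-Copin, A. Glazman, R. Peled, Y. Spinka, Macroscopic loops in the loop $O(n)$ model at Nienhuis' critical point, J. Eur. Math. Soc. 23 (2021).
\bibitem{DKKMO} H. Duminil-Copin, K. K. Kozlowski, D. Krachun, I. Manolescu, M. Oulamara, Rotational invariance in critical planar lattice models, arXiv:2012.11672.
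\bibitem{GPS} C. Garban, G. Pete, O. Schramm, Pivotal, cluster and interface measures for critical planar percolation, J. Amer. Math. Soc. 26 (2013).
\bibitem{HM} U. T. Hansen, I. Manolescu, Universality of large-scale geometry for critical random-cluster models, arXiv:2611.00425.
\bibitem{Ke} H. Kesten, The incipient infinite cluster in two-dimensional percolation, Probab. Theory Related Fields 73 (1986).
\bibitem{N1} B. Nienhuis, Exact critical point and critical exponents of $O(n)$ models in two dimensions, Phys. Rev. Lett. 49 (1982).
\bibitem{N2} B. Nienhuis, Critical spin-1 vertex models and $O(n)$ models, Internat. J. Modern Phys. B 4 (1990).
\bibitem{O} OpenAI, Conformal limits of critical square-lattice random-cluster interfaces, preprint (2026), github.com/openai/math.
\bibitem{SS} O. Schramm, S. Smirnov, On the scaling limits of planar percolation, Ann. Probab. 39 (2011).
\bibitem{Sm} S. Smirnov, Towards conformal invariance of 2D lattice models, Proceedings of the International Congress of Mathematicians, Madrid (2006), vol. II.
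\end{thebibliography}

\end{document}
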